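\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thmIntr}{Theorem}
\renewcommand{\thethmIntr}{\Alph{thmIntr}}
\newtheorem{corIntr}[thmIntr]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{QU}[lem]{Question}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
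\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Stab}{Stab}

\title{Fujita's conjecture for moduli spaces of sheaves on $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Fujita's very ampleness conjecture for the hyperkähler manifolds that arise as moduli spaces of stable sheaves, or of Bridgeland stable objects, on (twisted) $K3$ surfaces. If $X$ is such a manifold, of dimension $2n$, and $H$ is any ample line bundle on it, then $kH$ is very ample for $k\ge 2n+2$. Moreover, $kH$ is base point free for $k\ge n+1$, which is about half of Fujita's bound. It follows that both statements hold for every projective manifold of $K3^{[n]}$-type with Picard number at least $4$, and for all but finitely many polarized manifolds of $K3^{[n]}$-type of any given dimension and degree.
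\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be an ample line bundle on a complex projective manifold $X$. Fujita \cite{Fu1} conjectured that $K_X+kH$ is base point free for $k\ge\dim X+1$ and very ample for $k\ge\dim X+2$. For the first half, the quadratic bound of Angehrn--Siu \cite{AS} was gradually improved to a linear one \cite{Ha}, and a proof of the conjectured bound appears in the recent preprint \cite{OAI}. The second half requires the separation of tangent vectors and is much less understood. It holds for surfaces \cite{Re} and for special classes such as abelian and toric varieties, and it is open in general.

For a hyperkähler manifold of dimension $2n$, the conjecture predicts that $(2n+1)H$ is base point free and that $(2n+2)H$ is very ample. On a $K3$ surface, $2H$ is base point free and $3H$ is very ample by Saint-Donat's theorem \cite{SD}. In higher dimension, Rie\ss{} \cite{Ri} described base divisors. Base point freeness and very ampleness are known for the \emph{general} polarized manifold of $K3^{[n]}$-type whose degree is large in terms of $n$ and of the divisibility, see \cite[Corollary~3.9]{De} and \cite{Pi}. There are also results on projective normality when $H$ is assumed to be base point free \cite{MR}, and on global generation for moduli of sheaves on abelian surfaces \cite{KM}. As far as we know, Fujita's very ampleness bound was open even for arbitrary polarizations on the Hilbert schemes $S^{[n]}$ of $K3$ surfaces.

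In this paper we treat all polarizations on all the following manifolds. Call $X$ \emph{modular} if it is isomorphic to a moduli space $M_\sigma(v)$ of stable objects on a twisted projective $K3$ surface, with $v$ primitive, $v^2>0$, and $\sigma$ generic (see Section~\ref{sec:moduli}). This includes Hilbert schemes of $n\ge2$ points, moduli spaces of Gieseker stable sheaves with such a Mukai vector and a generic polarization, and all their hyperkähler birational models.

\begin{thmIntr}\label{thmA}
Let $X$ be a modular hyperkähler manifold of dimension $2n$, and let $H$ be an ample line bundle on $X$. Then:
\begin{enumerate}
\item $kH$ is base point free for every $k\ge n+1$.
\item $kH$ is very ample for every $k\ge 2n+2$.
\end{enumerate}
In particular, both halves of Fujita's conjecture hold for $X$.
\end{thmIntr}

Part (1) improves the bound $2n+1$ of \cite{OAI} for these manifolds, and does not depend on that work. Modular manifolds are special in their deformation class, but every non-isotrivial family contains one. Since Theorem~\ref{thmA} has no genericity assumption, we obtain:

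\begin{corIntr}\label{corB}
Let $n\ge2$. The conclusions of Theorem~\ref{thmA} hold:
\begin{enumerate}
\item for every polarized manifold $(X,H)$ of $K3^{[n]}$-type with Picard number at least $4$;
\item for all but finitely many isomorphism classes of polarized manifolds $(X,H)$ of $K3^{[n]}$-type with a given degree $H^{2n}$.
\end{enumerate}
\end{corIntr}

We do not expect any exceptions in (2), but we have not excluded them; see Section~\ref{sec:questions}.

The sections that we construct are determinantal. A line bundle on $M_\sigma(v)$ has the form $\theta(w)$ for a Mukai vector $w\perp v$. For a suitable $\sigma$, each semistable object $F$ of class $kw$ defines a section $\vartheta_F$ of $k\theta(w)$ that vanishes on $\{E:\Hom(E,F)\ne0\}$. It is enough to prove Theorem~\ref{thmA} for primitive $H$, so it follows from the next statement.

\begin{thmIntr}\label{thmC}
Let $(X,H)$ be as in Theorem~\ref{thmA}, with $H$ primitive. There is a presentation $(X,H)\cong(M_\sigma(v),\theta(w))$ such that the sections $\vartheta_F$, for $F$ semistable of class $kw$, have no common zero if $k\ge n+1$, and define a closed immersion if $k\ge 2n+2$.
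\end{thmIntr}

The use of such theta functions goes back to Faltings \cite{Fa}. Effective bounds for vector bundles on curves were obtained from dimension counts by Le Potier \cite{LP}, Popa \cite{Po} and Esteves--Popa \cite{EP}. See \cite{BDF} for quiver representations, and \cite{AK} for theta functions on moduli of sheaves in higher dimension. The counts on curves and quivers rely on the vanishing of $\Ext^2$, which fails on a $K3$ surface.

We count ranks of holomorphic $2$-forms instead, in the spirit of Mumford \cite{Mum} and O'Grady \cite{OG}. Together with Mukai's formula $\ext^1(B,B)=v(B)^2+2$ for stable $B$, this shows that the cone of a morphism $E\to F$ cannot break into smaller pieces when $F$ moves in a large family. A base point $E$ would then lie on one rational curve for each $F$, and a symplectic manifold does not contain so many rational curves through a point. To separate a subscheme of length $2$, we deform an extension of two objects whose theta functions both vanish on it. This is why the second bound is twice the first.

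\subsection*{Structure of the paper}
Section~\ref{sec:prelim} contains the background on moduli spaces, the choice of $\sigma$, and the estimate coming from $2$-forms. In Section~\ref{sec:cones} we apply this estimate to cones of morphisms. Theorems~\ref{thmA} and~\ref{thmC} are proved in Section~\ref{sec:proof}, and Corollary~\ref{corB} in Section~\ref{sec:def}. Section~\ref{sec:questions} lists some open questions.

\section{Preliminaries}\label{sec:prelim}

We work over $\bC$. ``Very general'' means outside a countable union of proper closed subsets. An object is \emph{simple} if its only endomorphisms are scalars. We omit shifts when composing morphisms.

\subsection{Moduli spaces of stable objects on $K3$ surfaces}\label{sec:moduli}

Let $S$ be a projective $K3$ surface, let $\alpha\in\mathrm{Br}(S)$, and put $\cD=\mathrm D^b(S,\alpha)$. Let $\Lambda$ be the algebraic part of the Mukai lattice $\widetilde H(S,\alpha,\bZ)$. It is even, of signature $(2,\rho(S))$, and Mukai vectors satisfy $\chi(B,B')=-(v(B),v(B'))$. Composition and trace give the Serre duality $\Ext^i(B,B')\cong\Ext^{2-i}(B',B)^\vee$.

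We write $\sigma=(Z,\cP)$ for a stability condition in the distinguished component $\Stab^\dagger(\cD)$. For an interval $J$, the category $\cP J$ consists of the objects whose Harder--Narasimhan factors have phases in $J$. The \emph{stable factors} of an object are the Jordan--Hölder factors of its Harder--Narasimhan factors.

Let $v\in\Lambda$ be primitive with $v^2=2n-2>0$. Then $\sigma$ is \emph{$v$-generic} if every semistable object of class $v$ is stable. The generic stability conditions form the chambers of a locally finite system of walls. An object that is stable in a chamber is semistable on the closure of that chamber. We use the following results; the twisted case is included in \cite{BM2}.

\begin{enumerate}
\item[(M1)] \cite[Theorem~1.1]{Br}, \cite[Section~3.1]{HMS}. Suppose that $x,y\in\Lambda$ span a positive definite plane that is not orthogonal to any class of square $-2$ in $\Lambda$. Then one of the two maps $(-,x)\pm i(-,y)$ is the central charge of some $\sigma\in\Stab^\dagger(\cD)$.

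\item[(M2)] \cite{BM1}, \cite[Sections~2 and~3]{BM2}. If $\sigma$ is $v$-generic, then $M_\sigma(v)$ is a projective hyperkähler manifold of $K3^{[n]}$-type, and the moduli stack is a $\mathbb G_m$-gerbe over it. There is a Hodge isometry $\theta$ from $v^\perp\subset\widetilde H(S,\alpha,\bZ)$ onto $H^2(M_\sigma(v),\bZ)$. We choose its sign so that, for $v(B)\perp v$, the class $\theta(v(B))$ is that of the line bundle with fibers $\det\RHom(E,B)^{-1}$.

\item[(M3)] \cite[Theorem~1.3]{BM1}, \cite[Theorem~1.2]{BM2}. If $\sigma$ is $v$-generic and $Z=(-,v)+i(-,w)$ with $w\perp v$, then $\theta(w)$ is ample. (It is a positive multiple of the Bayer--Macrì class $\ell_\sigma$.)

\item[(M4)] \cite[Theorem~12.1]{BM2}. If $\theta(w)$ is ample, there is no nonzero $a\in\Lambda$ with $a^2\ge-2$, $(a,w)=0$ and $|(a,v)|\le v^2/2$.

\item[(M5)] \cite[Theorem~1.3 and Section~9]{Ma}. Every $X$ of $K3^{[n]}$-type has a canonical extension of lattices and Hodge structures $H^2(X,\bZ)\subset\widetilde\Lambda(X)$, compatible with deformations, where $\widetilde\Lambda(X)$ is even unimodular of signature $(4,20)$. For $M_\sigma(v)$ it is $v^\perp\subset\widetilde H(S,\alpha,\bZ)$. If a Hodge isometry $H^2(X,\bZ)\to H^2(X',\bZ)$ extends to these lattices, then $X$ and $X'$ are bimeromorphic. If it also sends an ample class to an ample class, then it is induced by an isomorphism.
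\end{enumerate}

\subsection{A stability condition adapted to the polarization}

\begin{lem}\label{lem:normal}
Let $X$ be modular and let $H$ be ample and primitive. Then $(X,H)\cong(M_\sigma(v),\theta(w))$, where $w\perp v$ is primitive and $\sigma$ is $v$-generic with central charge $(-,v)+i(-,w)$.
\end{lem}

\begin{proof}
Write $X=M_{\sigma_0}(v)$ and $H=\theta_0(w_0)$. By (M4), no class of square $-2$ is orthogonal to both $v$ and $w_0$. So (M1) gives $\sigma$ with the required central charge, for one choice of $w=\pm w_0$.

A stable object $B$ has $v(B)^2=\ext^1(B,B)-2\ge-2$. A strictly semistable object of class $v$ would therefore have a stable factor whose class $a$ satisfies $a^2\ge-2$, $(a,w)=0$ and $0<(a,v)\le v^2/2$. This contradicts (M4). Hence $\sigma$ is $v$-generic, and $\theta(w)$ is ample on $M_\sigma(v)$ by (M3). The Hodge isometry $\pm\theta\circ\theta_0^{-1}$ sends $H$ to $\theta(w)$ and extends to $\pm\mathrm{id}$ on the Mukai lattice. We conclude by (M5).
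\end{proof}

We fix such a presentation until the end of Section~\ref{sec:proof}, and we put
\[
p=v^2=2n-2,\qquad d=w^2,\qquad s(B)=(v(B),v),\qquad t(B)=(v(B),w).
\]
Thus $p,d\ge2$, the functions $s$ and $t$ take integer values, and $Z=s+it$. We identify the points of $X$ with the stable objects of class $v$ and phase $0$. Note that
\[
k\ge n+1\iff 2k\ge p+4,
\]
and that this implies $k\ge3$.

Set $\varphi(x)=x^2/d+2$. The orthogonal complement of $\langle v,w\rangle$ in $\Lambda$ is negative definite, so every object $B$ satisfies
\begin{equation}\label{eq:hodge}
v(B)^2+2\le \frac{s(B)^2}{p}+\varphi(t(B)).
\end{equation}
By (M4), we also have
\begin{equation}\label{eq:wall}
|s(B)|>p/2\quad\text{if $B$ is stable and $t(B)=0$.}
\end{equation}
Unless stated otherwise, subobjects and quotients are taken in the heart $\cA=\cP(0,1]$. On $\cA$ we have $t\ge0$, with equality only on $\cP(1)$.

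\subsection{Theta divisors}\label{sec:theta}

Let $A\in\cP(0)$ have class a multiple of $v$, and let $F\in\cP(\frac12)$ have class $kw$. By comparison of phases and Serre duality, $\Ext^i(A,F)=0$ for $i\ne0,1$. Since $v\perp w$,
\begin{equation}\label{eq:chi}
\hom(A,F)=\ext^1(A,F)=\hom(F,A[1]).
\end{equation}
When $A$ or $F$ moves in a family, $\RHom(A,F)$ is therefore computed near a given member by a square matrix of functions
\begin{equation}\label{eq:matrix}
M\colon\Hom(A,F)\otimes\cO\longrightarrow\Ext^1(A,F)\otimes\cO
\end{equation}
that vanishes at this member. The first derivatives of $M$ are connecting homomorphisms. Up to sign, the derivative along $\zeta\in\Ext^1(F,F)$ is $f\mapsto\zeta f$, and the derivative along $\tau\in\Ext^1(A,A)$ is $f\mapsto f\tau$.

For fixed $F$ and $A=E$ moving in $X$, the local functions $\det M$ define a section $\vartheta_F\in H^0(X,kH)$, by (M2). Its zero scheme $\Theta_F$ is supported on $\{E:\Hom(E,F)\ne0\}$. Up to a scalar, $\vartheta_{F\oplus F'}=\vartheta_F\vartheta_{F'}$.

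Let $Y_k$ be the moduli space of \emph{simple} objects of class $kw$ in $\cP(\frac12)$. Semistability is open \cite{To,BM2}, so $Y_k$ is open in the algebraic space of simple complexes without negative self-extensions. It is thus smooth, of pure dimension $k^2d+2$, with tangent spaces $\Ext^1(F,F)$; see \cite{Muk,In}, and \cite{Pe} for a version that covers the twisted case. Universal families exist étale locally. For $E\in X$ we put
\[
\Gamma_k(E)=\{F\in Y_k:\Hom(E,F)\ne0\}.
\]
Locally, this is the zero set of the single function $\det M$.

\begin{lem}\label{lem:nonempty}
For all $k\ge1$ and $E\in X$, the set $\Gamma_k(E)$ is nonempty. In particular, so is $Y_k$.
\end{lem}

\begin{proof}
Choose a $w$-generic $\sigma'$ in a chamber whose closure contains $\sigma$. The points of $M_{\sigma'}(w)$ are represented by objects of $\cP(\frac12)$. If $\Hom(E,F)=0$ for all of them, then $\RHom(F,E)=0$ for all of them, and $\theta(v)=0$ on $M_{\sigma'}(w)$. This contradicts (M2). So $\Hom(E,F_1)\ne0$ for some $F_1\in M_{\sigma'}(w)$.

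Choose further points $F_2,\dots,F_k$ so that all the $F_j$ are distinct. For $j\ge2$ we have $\ext^1(F_j,F_1)=d>0$. Take an extension $F_1\to F\to\bigoplus_{j\ge2}F_j$ whose components are all nonzero. There are no nonzero morphisms between distinct $F_j$, so $F$ is simple. Finally, $\Hom(E,F_1)$ injects into $\Hom(E,F)$.
\end{proof}

For $A$ as above and $F\in Y_k$, consider the \emph{Petri map}
\[
\mu_{A,F}\colon\Hom(A,F)\otimes\Hom(F,A[1])\longrightarrow\Ext^1(F,F),\qquad f\otimes g\longmapsto fg.
\]

\begin{lem}\label{lem:petri}
Let $W\subset Y_k$ be a reduced locally closed subspace of pure codimension $c$ on which $\hom(A,-)$ is constant. Then $\rk\mu_{A,F}\le c$ for every $F\in W$.
\end{lem}

\begin{proof}
The matrix \eqref{eq:matrix} vanishes identically on $W$ near $F$. So $\zeta f=0$ for all $f\in\Hom(A,F)$ and all $\zeta$ in the Zariski tangent space $T_FW$. The image of $\mu_{A,F}$ is then orthogonal to $T_FW$ for the Serre pairing, and $T_FW$ has codimension at most $c$.
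\end{proof}

\subsection{An estimate from the symplectic form}

Here $K_0(\cD)$ is the full Grothendieck group, not its numerical quotient. The next lemma is a variant of Mumford's argument on zero-cycles \cite{Mum}; compare \cite{OG}.

\begin{lem}\label{lem:rank}
Fix $\gamma\in K_0(\cD)$ and irreducible closed subspaces $W_j\subset Y_{k_j}$ of codimension at most $1$, for $1\le j\le r$. A very general $(F_1,\dots,F_r)\in\prod W_j$ has the following property. Whenever
\[
\gamma+\sum_j\pm[F_j]=\sum_i\pm[B_i]\quad\text{in }K_0(\cD)
\]
for some signs and some stable objects $B_i$, we have
\[
\sum_j k_j^2d\le\sum_i\bigl(v(B_i)^2+2\bigr).
\]
\end{lem}

\begin{proof}
Let $\cB$ be a family of objects of $\cD$ over a smooth affine variety $T$, with Kodaira--Spencer maps $\kappa\colon T_zT\to\Ext^1(\cB_z,\cB_z)$. It defines a $2$-form on $T$ by
\[
\omega_\cB(x,y)=\tr\bigl(\kappa(x)\kappa(y)\bigr)\in H^2(S,\cO_S)\cong\bC.
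\]
Its rank at $z$ is at most $\ext^1(\cB_z,\cB_z)$, and it vanishes for a constant family. It is also additive on exact triangles of families. Indeed, if $\alpha$ is trivial, then $\omega_\cB$ is a fixed nonzero multiple of the component of $\mathrm{ch}_2(\cB)\in H^2(S\times T,\Omega^2)$ in $H^2(\cO_S)\otimes H^0(\Omega^2_T)$, by the formula for the Chern character in terms of the Atiyah class \cite[Chapter~10]{HL}. In general, tensor $\cB$ with a fixed nonzero $\alpha^{-1}$-twisted vector bundle on $S$; this multiplies $\omega_\cB$ by the rank of the bundle.

Choose an irreducible affine variety $U$, étale over the smooth locus of $\prod W_j$, that carries universal families $\cF_j$. The form defined above is nondegenerate on $Y_{k_j}$ by Serre duality. Restriction to a hyperplane lowers its rank by $2$. So, for any signs, $\sum\pm\omega_{\cF_j}$ has rank at least $\sum k_j^2d$ at every point of $U$.

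Let $L\subset\bC$ be a countable algebraically closed field over which $S$, $\alpha$, $U$, the $\cF_j$ and an object representing $\gamma$ are defined. Denote by $U_L$ the model of $U$. A very general point of $U$ lies over the generic point of $U_L$, so it gives an inclusion $L[U_L]\subset\bC$.

Suppose that a relation as in the statement holds at such a point. It follows from finitely many exact triangles, and these are defined over a finitely generated $L[U_L]$-algebra $R\subset\bC$. After localizing $R$, the variety $T=\operatorname{Spec}(R\otimes_L\bC)$ is smooth over $U$. The triangles become triangles of families over $T$. The family representing $\gamma$ is constant, and the original objects are the fibers at the point $z\in T$ given by $R\subset\bC$. By additivity, the pullback of $\sum\pm\omega_{\cF_j}$ to $T$ equals $\sum\pm\omega_{\cB_i}$. Comparing ranks at $z$ gives $\sum k_j^2d\le\sum\ext^1(B_i,B_i)$, which is the claim.
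\end{proof}

\section{Cones of morphisms}\label{sec:cones}

Let $E\in X$ and $F\in Y_k$. To morphisms $f\colon E\to F$ and $g\colon F\to E[1]$ we attach objects $C_f$ and $G_g$ by the exact triangles
\[
E\xrightarrow{f}F\xrightarrow{\iota}C_f\xrightarrow{\pi}E[1],
\qquad
E\to G_g\to F\xrightarrow{g}E[1].
\]
Their central charges are $Z(C_f)=-p+ikd$ and $Z(G_g)=p+ikd$.

\subsection{Subobjects and quotients}

\begin{lem}\label{lem:arith}
Let $k\ge n+1$, and let $t_1,\dots,t_m$ be positive integers.
\begin{enumerate}
\item If $\sum t_i<kd$, then $\sum\varphi(t_i)\le k^2d-p-2+1/d$.
\item If $\sum t_i=kd$ and $m\ge2$, then $\sum\varphi(t_i)\le k^2d-p+2/d$.
\end{enumerate}
\end{lem}

\begin{proof}
For fixed $m$ and $N=\sum t_i$, convexity shows that the sum is largest for $(N-m+1,1,\dots,1)$. Its value there is $\varphi(N-m+1)+(m-1)\varphi(1)$, a convex function of $m\in[1,N]$.

In (1) we may add terms equal to $1$ and assume that $N=kd-1\ge2d$. Then $\varphi(N)-N\varphi(1)=(N-1)(N/d-2)\ge0$, so the maximum is attained at $m=1$. It equals $k^2d-2k+2+1/d$, and $2k\ge p+4$.

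In (2), remove one term equal to $1$ from the extremal sequence, apply (1), and add $\varphi(1)=2+1/d$.
\end{proof}

\begin{prop}\label{prop:one}
Let $k\ge n+1$ and $E\in X$, and let $W\subset Y_k$ be irreducible and closed, of codimension at most $1$. For a very general $F\in W$, the following hold:
\begin{enumerate}
\item $F$ is stable.
\item For every nonzero $f\colon E\to F$, we have $C_f\in\cP(\frac12,1)$. Every nonzero subobject $C'\subset C_f$ that lies in $\cP(\frac12,1]$ has $t(C')=kd$.
\item For every nonzero $g\colon F\to E[1]$, we have $G_g\in\cP(0,\frac12)$. The only nonzero quotient of $G_g$ that lies in $\cP(0,\frac12)$ is $G_g$ itself.
\end{enumerate}
\end{prop}

\begin{proof}
We take $F$ as in Lemma~\ref{lem:rank} for $\gamma=0$ and for $\gamma=\pm[E]$. The stable factors of $F$ have $s=0$. If there were at least two, then \eqref{eq:hodge} and Lemma~\ref{lem:arith}(2) would give $k^2d\le k^2d-p+2/d$, which is false. This proves (1).

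\emph{Claim.} The class $[F]-[E]$ is not a sum of $m\ge2$ classes of stable objects $B_i\in\cP(\frac12,1)$. The class $[F]+[E]$ is not a sum of $m\ge2$ classes of stable objects $B_i\in\cP(0,\frac12)$.

In either case, the $|s(B_i)|$ would be positive integers with sum $p$, and the $t(B_i)$ positive integers with sum $kd$. In particular $\sum s(B_i)^2\le(p-1)^2+1$. Lemma~\ref{lem:rank}, \eqref{eq:hodge} and Lemma~\ref{lem:arith}(2) then give
\[
k^2d\le\sum_i\bigl(v(B_i)^2+2\bigr)\le\Bigl(p-2+\frac2p\Bigr)+\Bigl(k^2d-p+\frac2d\Bigr)\le k^2d.
\]
So equality holds at every step. This forces $p=d=2$, hence $m=2$ and $|s(B_i)|=1$. By strict convexity of $\varphi$, one of the $B_i$ has $t(B_i)=1$. Equality in \eqref{eq:hodge} gives $v(B_i)^2=1$ for this object, which is impossible in an even lattice. The claim follows.

The object $C_f$ is an extension of $E[1]$ by $F$, so it lies in $\cP[\frac12,1]$. A stable subobject of phase $1$ has no nonzero map to $F$, so it would map isomorphically onto $E[1]$. A stable quotient of phase $\frac12$ receives no nonzero map from $E[1]$, so by (1) the object $F$ would map isomorphically onto it. Either would split the triangle, whereas $f\ne0$. Hence $C_f\in\cP(\frac12,1)$. The same argument, in the heart $\cP(-\frac12,\frac12]$, shows that $G_g\in\cP(0,\frac12)$.

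Let $C'$ be as in (2), and suppose that $t(C')<kd$. Replace $C'$ by the preimage of the largest subobject of $C_f/C'$ that lies in $\cP(1)$. This does not change $t(C')$. Now $C'$ and $C_f/C'$ are both nonzero and both lie in $\cP(\frac12,1)$, so their stable factors contradict the claim.

For (3), every subobject of $G_g$ lies in $\cP(0,\frac12)$. A proper nonzero quotient in $\cP(0,\frac12)$, together with its kernel, would therefore contradict the claim.
\end{proof}

\subsection{Morphisms between cones}

In this subsection we fix $k_1,k_2\ge n+1$, two points $E,E'\in X$ (possibly equal), and irreducible closed subspaces $W_j\subset Y_{k_j}$ of codimension at most $1$.

\begin{prop}\label{prop:two}
Let $(F_1,F_2)\in W_1\times W_2$ be very general. For all nonzero $f\colon E\to F_1$ and $g\colon F_2\to E'[1]$, we have $\Hom(G_g,C_f)=0$.
\end{prop}

\begin{proof}
Both objects lie in $\cA$ by Proposition~\ref{prop:one}. Suppose that there is a nonzero morphism, with kernel $K$, image $I$ and cokernel $Q$. For an object $B$, let $\delta(B)=\sum(v(B_i)^2+2)$, where $B_i$ runs over the stable factors of $B$. Since $[Q]-[K]=[F_1]-[F_2]-[E]-[E']$, Lemma~\ref{lem:rank} gives
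\begin{equation}\label{eq:two}
(k_1^2+k_2^2)d\le\delta(K)+\delta(Q).
\end{equation}
We have $K\in\cP(0,\frac12)$ and $Q\in\cP(\frac12,1]$. So $s$ is positive on the stable factors of $K$ and negative on those of $Q$, and only $Q$ can have factors with $t=0$. Also $t(I)>0$, because $I\subset C_f$. Therefore
\[
s(K)=p-s(I),\qquad -s(Q)=p+s(I),\qquad t(K)<k_2d,\qquad t(Q)<k_1d.
\]

Assume first that $I\in\cP(\frac12)$. Then $s(K)=-s(Q)=p$, and by \eqref{eq:wall} at most one factor of $Q$ has $t=0$. From \eqref{eq:hodge} and Lemma~\ref{lem:arith}(1) we get
\[
\delta(K)\le p+(k_2^2d-p-2+1/d),\qquad
\delta(Q)\le p+2+(k_1^2d-p-2+1/d).
\]
The sum is at most $(k_1^2+k_2^2)d-1$, which contradicts \eqref{eq:two}.

Assume now that $I\notin\cP(\frac12)$. If the first Harder--Narasimhan factor of $I$ has phase $>\frac12$, then Proposition~\ref{prop:one}(2) applied to this factor gives $t(Q)=0$. Otherwise the last factor has phase $<\frac12$, and Proposition~\ref{prop:one}(3) gives $K=0$. In both cases $t(K)+t(Q)<k_jd$ for some $j\in\{1,2\}$. The values of $|s|$ on the factors of $K$ and $Q$ add up to $2p$, so by \eqref{eq:wall} at most three factors have $t=0$. Hence
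\[
\delta(K)+\delta(Q)\le 4p+6+(k_j^2d-p-2+1/d)<k_j^2d+3p+5.
\]
But $k_{3-j}^2d\ge(p+4)^2/2>3p+5$, and this again contradicts \eqref{eq:two}.
\end{proof}

\begin{cor}\label{cor:two}
Let $(F_1,F_2)\in W_1\times W_2$ be very general.
\begin{enumerate}
\item If $f\colon E\to F_1$ and $g\colon F_2\to E[1]$ are nonzero, then $fg\ne0$.
\item Let $0\to E\xrightarrow{a}A\xrightarrow{b}E'\to0$ be exact in $\cP(0)$. Suppose that $\tilde f\colon A\to F_1$ is nonzero on every nonzero subobject of $A$ in $\cP(0)$. Then $\tilde f\tilde g\ne0$ for every nonzero $\tilde g\colon F_2\to A[1]$.
\end{enumerate}
\end{cor}

\begin{proof}
We use Proposition~\ref{prop:two} for the two pairs $(E,E)$ and $(E,E')$.

(1) If $fg=0$, then $g$ lifts to a nonzero morphism $F_2\to C_f$. Its composition with $G_g\to F_2$ is still nonzero, since $\Hom(E[1],C_f)=0$ by Proposition~\ref{prop:one}(2). This contradicts Proposition~\ref{prop:two}.

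(2) Suppose that $\tilde f\tilde g=0$. Put $f=\tilde fa$, which is nonzero, and $g=b\tilde g$. If $g=0$, then $\tilde g=ag_0$ with $g_0\ne0$ and $fg_0=0$, contrary to (1). So $g\ne0$.

The morphism $\iota\tilde f\colon A\to C_f$ vanishes on $E$, so $\iota\tilde f=\psi b$ for some $\psi\colon E'\to C_f$. As $\psi g=\iota\tilde f\tilde g=0$, the morphism $\psi$ extends to $G_g$. Hence $\psi=0$ by Proposition~\ref{prop:two}. Thus $\iota\tilde f=0$, and $\tilde f=fr$ for some $r\colon A\to E$. The kernel of $r$ in $\cP(0)$ is nonzero, because $A$ has length $2$ there. Since $\tilde f$ vanishes on it, we have a contradiction.
\end{proof}

\section{Proof of Theorems~\ref{thmA} and~\ref{thmC}}\label{sec:proof}

\subsection{Rational curves through a point}

The following lemma holds for any polarized holomorphic symplectic manifold of dimension $2n$. The argument with the Hilbert polynomial in its proof goes back to Kobayashi--Ochiai \cite{KO} and Fujita \cite{Fu2}.

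\begin{lem}\label{lem:curves}
Let $x\in X$ and $e\ge n$. The scheme $\cR$ of morphisms $u\colon\bP^1\to X$ with $u(0)=x$ and $\deg u^*H=e$ has dimension at most $(n+1)e$.
\end{lem}

\begin{proof}
Let $T$ be a smooth dense open subset of an irreducible component of $\cR_{\mathrm{red}}$. Let $V$ be the closure of the image of the evaluation map $\bP^1\times T\to X$, and put $m=\dim V\ge1$. Every holomorphic $2$-form on $\bP^1\times T$ comes from $T$. The pullback of the symplectic form restricts to zero on $\{0\}\times T$, so it is zero. Thus $V$ is isotropic, and $m\le n$.

Let $V^\nu$ be the normalization of $V$, and let $\widetilde V\to V^\nu$ be a projective resolution, with canonical class $K$. We still write $H$ for the pullbacks. After shrinking $T$, the curves lift to a dominant family on $\widetilde V$. A general member $\tilde u$ is free, so
\[
\dim T\le h^0(\tilde u^*T_{\widetilde V})=-\deg\tilde u^*K+m.
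\]
If $K+jH$ is effective for some $1\le j\le m$, then it has nonnegative degree on $\tilde u$. In this case $\dim T\le me+m\le(n+1)e$.

Suppose that no such $j$ exists. By Kawamata--Viehweg vanishing, the polynomial $P(j)=\chi(K+jH)$ equals $h^0(K+jH)$ for $j\ge1$. So it vanishes at $1,\dots,m$, and $P(j)=H^m\binom{j-1}{m}$. Comparing the coefficient of $j^{m-1}$ with Riemann--Roch gives $(K+(m+1)H)\cdot H^{m-1}=0$. Since $P(m+1)>0$, there is an effective divisor $\Delta\sim K+(m+1)H$, and it must be exceptional over $V^\nu$. It follows that
\[
H^m=P(m+1)=h^0(\widetilde V,\Delta)=1,\qquad
h^0(V^\nu,H)=h^0(\widetilde V,H+\Delta)=P(m+2)=m+1.
\]
A polarized variety of dimension $m$ and degree $1$ with $m+1$ independent sections is $(\bP^m,\cO(1))$ \cite[Theorem~1.1]{KO}. The evaluation map lifts to $V^\nu=\bP^m$. The lift contracts $\{0\}\times T$, because $V^\nu\to V$ is finite. Morphisms $\bP^1\to\bP^m$ of degree $e$ with a given value at $0$ depend on $(m+1)e$ parameters, so $\dim T\le(n+1)e$.
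\end{proof}

\subsection{Base point freeness for $k\ge n+1$}

\begin{prop}\label{prop:diag}
Let $k\ge n+1$ and $E\in X$, and let $W\subset Y_k$ be irreducible and closed, of codimension at most $1$. For a very general $F\in W$ and all nonzero $f\colon E\to F$ and $g\colon F\to E[1]$, we have $fg\ne0$.
\end{prop}

\begin{proof}
Let $\cR$ be as in Lemma~\ref{lem:curves}, with $x=E$ and $e=kd$. By Tsen's theorem, each $u\in\cR$ is induced by a family $\cE_u$ on $S\times\bP^1$, unique up to twisting by $\cO_{\bP^1}(j)$. Consider the objects
\begin{equation}\label{eq:special}
R\pr_{S*}\bigl(\cE_u(j)\bigr)[1],\qquad u\in\cR,\quad j\in\bZ.
\end{equation}
Apply Tsen's theorem at geometric generic points and use Noetherian induction. This covers $\cR$ by finitely many varieties, quasi-finite over $\cR$, on which the $\cE_u$ fit into algebraic families. Hence the points of $Y_k$ of the form \eqref{eq:special} lie in countably many subvarieties of dimension at most
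\[
\dim\cR\le(n+1)kd\le k^2d<\dim W.
\]
So we may assume that $F$ is not of this form, and that it satisfies Proposition~\ref{prop:one}.

Suppose that $fg=0$. Then $g=\pi\iota'$ for some $\iota'\colon F\to C_f$. We have $\iota\ne0$, $\pi\iota=0$ and $\pi\iota'\ne0$, so $\iota$ and $\iota'$ are linearly independent.

Every nonzero $\lambda\colon F\to C_f$ is injective in $\cA$. Otherwise its image is a proper nonzero quotient of the stable object $F$. This image lies in $\cP(\frac12,1]$ and has $t<kd$, contrary to Proposition~\ref{prop:one}(2). The cokernel of $\lambda$ has class $-v$, so it has $t=0$ and lies in $\cP(1)$. It is therefore of the form $E_\lambda[1]$ with $E_\lambda\in X$.

The pencil spanned by $\iota$ and $\iota'$ thus defines a family $\cE$ of points of $X$, through an exact triangle
\[
\cE\longrightarrow F\boxtimes\cO_{\bP^1}(-1)\longrightarrow C_f\boxtimes\cO_{\bP^1}\longrightarrow\cE[1].
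\]
Let $u\colon\bP^1\to X$ be the induced morphism, where $0\in\bP^1$ corresponds to $\iota$. Then $u(0)=E$. By (M2) and the triangle, $\deg u^*H=-\chi(F,B)=kd$, where $B$ is any object of class $w$. So $u\in\cR$. Twisting the triangle by $\cO_{\bP^1}(-1)$ and pushing forward gives $R\pr_{S*}(\cE(-1))\cong F[-1]$. Hence $F$ is of the form \eqref{eq:special}, a contradiction.
\end{proof}

\begin{cor}\label{cor:free}
Let $k\ge n+1$ and $E\in X$. Then $\Gamma_k(E)$ is nonempty and of pure codimension $1$ in $Y_k$. A very general point $F$ of each of its components has $\hom(E,F)=1$.
\end{cor}

\begin{proof}
Let $W$ be as in Proposition~\ref{prop:diag}, of codimension $c$, and let $F\in W$ be very general. Then $\hom(E,-)$ is constant on $W$ near $F$. If $f\colon E\to F$ is nonzero, the map $g\mapsto fg$ is injective by Proposition~\ref{prop:diag}. So \eqref{eq:chi} and Lemma~\ref{lem:petri} give $\hom(E,F)\le c$.

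For $c=0$, this shows that $\Gamma_k(E)$ contains no component of $Y_k$. It is therefore a hypersurface, and it is nonempty by Lemma~\ref{lem:nonempty}. The case $c=1$ gives the last assertion.
\end{proof}

In particular, for $k\ge n+1$ and every $E\in X$ there is an $F\in Y_k$ with $\vartheta_F(E)\ne0$. This proves the first half of Theorem~\ref{thmC}.

\subsection{Very ampleness for $k\ge 2n+2$}

\begin{prop}\label{prop:va}
Let $k\ge2n+2$, and let $\xi\subset X$ be a subscheme of length $2$. There is an object $F\in\cP(\frac12)$ of class $kw$ such that $\Theta_F\cap\xi$ has length $1$.
\end{prop}

\begin{proof}
We attach to $\xi$ an extension $0\to E\to A\to E'\to0$ in $\cP(0)$. If $\xi=\{E,E'\}$ is reduced, let $A=E\oplus E'$. If $\xi$ is given by a nonzero tangent vector $\tau\in\Ext^1(E,E)$, let $E'=E$ and let $A$ be the extension of class $\tau$.

Write $k=k_1+k_2$ with $k_1,k_2\ge n+1$, and suppose that the statement fails. Then it also fails for $k_1$ and for $k_2$: by Corollary~\ref{cor:free}, we can add to any object a direct summand of the complementary class whose theta divisor misses $\xi$. So for $l\in\{k_1,k_2,k\}$ and $F\in Y_l$, the scheme $\Theta_F$ contains $\xi$ as soon as it meets $\xi$. It follows that $\Gamma_l(E)=\Gamma_l(E')$, and that
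\begin{equation}\label{eq:star}
\hom(E,F)=\hom(E',F)=1\quad\Longrightarrow\quad\hom(A,F)=2.
\end{equation}
This implication is clear if $\xi$ is reduced. Otherwise, let $f$ span $\Hom(E,F)$. By Section~\ref{sec:theta}, the inclusion $\xi\subset\Theta_F$ means that $f\tau=0$, so $f$ extends to $A$.

Choose components $W_j$ of $\Gamma_{k_j}(E)$ and a very general $(F_1,F_2)\in W_1\times W_2$. The $F_j$ are stable and not isomorphic. By Corollary~\ref{cor:free}, $\hom(E,F_j)=\hom(E',F_j)=1$. By \eqref{eq:star} and \eqref{eq:chi}, both factors in the source of the composition map
\[
\mu\colon\Hom(A,F_1)\otimes\Hom(F_2,A[1])\longrightarrow\Ext^1(F_2,F_1)
\]
have dimension $2$. We show that $\rk\mu\ge2$ and that $\rk\mu\le1$.

\emph{The lower bound.} If $\xi$ is reduced, the stable subobjects of $A$ in $\cP(0)$ are $E$ and $E'$. Otherwise $E$ is the only one, and $\Hom(A,F_1)\to\Hom(E,F_1)$ is onto. In both cases some $\tilde f\colon A\to F_1$ is nonzero on every nonzero subobject. By Corollary~\ref{cor:two}(2), the map $\mu(\tilde f\otimes-)$ is injective. So $\rk\mu\ge2$.

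\emph{The upper bound.} Take a general $\eta\in\Ext^1(F_2,F_1)$, and let
\[
0\to F_1\xrightarrow{i}F\xrightarrow{q}F_2\to0
\]
be the corresponding extension. Then $F$ is simple, so $F\in Y_k$. Since $\ext^1(F_2,F_1)=k_1k_2d>4$, the class $\eta$ is not in the image of $\mu$.

Let $f_2$ span $\Hom(E,F_2)$ and let $g_1$ span $\Hom(F_1,E[1])$. By Corollary~\ref{cor:two}(1) with the indices exchanged, $f_2g_1\in\Ext^1(F_1,F_2)$ is nonzero. As $\eta$ is general, Serre duality gives $\eta f_2g_1\ne0$. In particular $\eta f_2\ne0$, so $f_2$ does not lift to $F$, and $\hom(E,F)=1$. In the same way $\hom(E',F)=1$.

By semicontinuity, these two equalities hold on a neighborhood of $F$ in the hypersurface $\Gamma_k(E)=\Gamma_k(E')$. By \eqref{eq:star}, $\hom(A,-)=2$ on this neighborhood. Lemma~\ref{lem:petri} now gives $\rk\mu_{A,F}\le1$.

The maps
\[
\Hom(A,F_1)\to\Hom(A,F),\qquad\Hom(F_2,A[1])\to\Hom(F,A[1])
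\]
are injective, because $\Hom(A,F_2[-1])=\Hom(F_1,A)=0$. All four spaces have dimension $2$, so both maps are bijective. They identify $\mu_{A,F}$ with $\beta\circ\mu$, where $\beta$ is the composition
\[
\Ext^1(F_2,F_1)\xrightarrow{\,i\circ-\,}\Ext^1(F_2,F)\xrightarrow{\,-\circ q\,}\Ext^1(F,F).
\]
The kernel of the first arrow is $\bC\eta$. The second arrow is injective, because $\Hom(F,F)\to\Hom(F_1,F)=\bC i$ is onto. So $\beta$ is injective on the image of $\mu$, and $\rk\mu\le1$. This contradiction proves the proposition.
\end{proof}

By Corollary~\ref{cor:free}, there is also an $F'\in Y_k$ with $\Theta_{F'}\cap\xi=\varnothing$. The restrictions of $\vartheta_F$ and $\vartheta_{F'}$ then span $H^0(\xi,kH|_\xi)$. This completes the proof of Theorem~\ref{thmC}, and hence of Theorem~\ref{thmA}. \qed

\section{Deformations}\label{sec:def}

We now let $X$ be any projective manifold of $K3^{[n]}$-type, with $n\ge2$. The following criterion is known; see \cite{Hu} and \cite{Pr}.

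\begin{lem}\label{lem:modular}
If $\widetilde\Lambda(X)$ contains a nonzero isotropic class of type $(1,1)$, then $X$ is modular. This is the case if $\rho(X)\ge4$.
\end{lem}

\begin{proof}
The algebraic part of $\widetilde\Lambda(X)$ is nondegenerate, of signature $(2,\rho(X)-1)$. If it contains a nonzero isotropic class, then it contains a rescaled hyperbolic plane. By \cite[Section~2]{Hu}, this implies that $\widetilde\Lambda(X)$ is Hodge isometric to the Mukai lattice of a twisted $K3$ surface. The surface is projective because of the signature. By (M5), $X$ is birational to some $M_\sigma(v)$. Every hyperkähler birational model of $M_\sigma(v)$ has the form $M_{\sigma'}(v)$ with $\sigma'$ generic \cite[Theorem~1.2]{BM2}, so $X$ is modular. The last assertion follows from Meyer's theorem: an indefinite lattice of rank at least $5$ is isotropic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
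Part (1) follows from Theorem~\ref{thmA} and Lemma~\ref{lem:modular}. For (2) we use the usual density argument for Noether--Lefschetz loci, as in \cite{Og}.

By Matsusaka's theorem, the pairs $(X,H)$ under consideration are the fibers of a polarized family over a scheme $T$ of finite type. By taking products of sections, it is enough to check base point freeness for $n+1\le k\le2n+1$ and very ampleness for $2n+2\le k\le3n+2$. Each of these conditions is Zariski open, by Kodaira vanishing and base change. So the locus $T'\subset T$ where a conclusion fails is closed. By Theorem~\ref{thmA}, no fiber over $T'$ is modular.

Suppose that infinitely many isomorphism classes occur over $T'$. By the local Torelli theorem, there is a holomorphic disc in $T'$ on which the period map is not constant. Identify the lattices $\widetilde\Lambda(X_z)$ over this disc with a fixed lattice $\widetilde\Lambda$, and let $\omega(z)\in\widetilde\Lambda_\bC$ be a holomorphic lift of the period map.

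The real vectors orthogonal to $\omega(0)$ form a space of signature $(2,20)$, which is spanned by its isotropic vectors. If all of them were orthogonal to every $\omega(z)$, then $\omega(z)$ would stay in the plane spanned by $\omega(0)$ and $\overline{\omega(0)}$. This plane contains only two isotropic lines, so the period would be constant. Hence there is a real isotropic vector $x$ such that the function $z\mapsto(x,\omega(z))$ vanishes at $0$ but not identically.

The lattice $\widetilde\Lambda$ is isotropic, so its rational isotropic vectors are dense among the real ones. By Hurwitz's theorem, a rational isotropic vector $x'$ close to $x$ satisfies $(x',\omega(z))=0$ for some $z$ in the disc. Then $X_z$ is modular by Lemma~\ref{lem:modular}, a contradiction.
\end{proof}

\section{Final questions and comments}\label{sec:questions}

An exception in Corollary~\ref{corB}(2) would be an isolated point of its moduli space with Picard number at most $3$. Every projective manifold of $K3^{[n]}$-type is expected to be a moduli space of stable objects in a noncommutative $K3$ surface; see \cite{MM} for a construction of such categories. Since our arguments are mostly categorical, we expect a positive answer to the following question.

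\begin{QU}
Does Theorem~\ref{thmA} hold for every polarized manifold of $K3^{[n]}$-type?
\end{QU}

For $n=1$ the two bounds of Theorem~\ref{thmA} read $2$ and $4$. The first is optimal for $K3$ surfaces, while the second can be lowered to $3$. We do not know the optimal bounds for $n\ge2$. The number $n+1$ enters the proof twice, through Lemma~\ref{lem:arith} and through Lemma~\ref{lem:curves}, and the latter does not depend on the deformation type.

\begin{QU}
Let $H$ be an ample line bundle on an arbitrary hyperkähler manifold of dimension $2n$. Is $(n+1)H$ base point free? Is $(n+2)H$ very ample?
\end{QU}

The first case to consider is that of generalized Kummer varieties. There one has $v^2=2n+2$, so the estimates of Section~\ref{sec:cones} would have to be sharpened to reach Fujita's bound.

\end{document}
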